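# Landau Damping for Weakly Collisional Plasmas in a Uniform Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson–Landau system on $\mathbb T^3\times\mathbb R^3$ with a uniform magnetic field $B$ of arbitrary strength and small collision frequency $\nu$. If the direction of $B$ is badly approximable, we prove that the Maxwellian is globally stable under Sobolev perturbations of size $\epsilon\nu^{1/3}$, with enhanced dissipation and with Landau damping uniform in $\nu$. The arithmetic condition is necessary for such damping up to the square root of a logarithm. In particular, for almost every direction no algebraic decay rate holds uniformly in $\nu$, even for the linearized equation.

## 1. Introduction

Consider the magnetized Vlasov–Poisson–Landau system
$$
\begin{cases}\partial_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_vF=\nu Q(F,F),\\ E=\nabla_x\Delta_x^{-1}\big(\int F\,dv-1\big),\end{cases}\tag{1.1}
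$$
for $(t,x,v)\in[0,\infty)\times\mathbb T^3\times\mathbb R^3$. Here $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ carries the normalized measure, $B\in\mathbb R^3\setminus\{0\}$ is constant, and $\nu>0$ is the collision frequency. The Landau operator with Coulomb potential is
$$
Q(g,u)=\nabla_v\cdot\big(A[g]\nabla_vu-b[g]u\big),\qquad A[g]=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big)*g,\qquad b[g]=-\frac{2v}{|v|^3}*g .
$$
The Maxwellian $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ is a steady state. Set
$$
\mathcal T=\partial_t+v\cdot\nabla_x+(v\times B)\cdot\nabla_v,\qquad Lu=Q(M,u)+Q(u,M),\qquad \mathcal L=\mathcal T-\nu L .
$$
The perturbation $f=F-M$ and its density $\rho=\int f\,dv$ satisfy
$$
\mathcal Lf+E\cdot\nabla_vM+E\cdot\nabla_vf=\nu Q(f,f),\qquad E=\nabla_x\Delta_x^{-1}\rho,\qquad f(0)=f_{\rm in}.\tag{1.2}
$$
We take data with the same mass, momentum and total energy as $M$:
$$
\iint f\,dvdx=0,\qquad \iint vf\,dvdx=0,\qquad \iint|v|^2f\,dvdx+\int|E|^2dx=0.\tag{1.3}
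$$
The flow preserves (1.3), since the magnetic field does no work and only rotates the total momentum.

### 1.1. Statement and Discussion of Main Result

We ask how large a Sobolev perturbation can be, in terms of $\nu$, while the solution stays close to $M$ and $E$ decays at a rate independent of $\nu$. For $B=0$, nonlinear Landau damping without collisions goes back to [MV11], and the weakly collisional problem is well understood:

- [G12]: size $\epsilon\nu$ $\longrightarrow$ asymptotic stability;
- [B17]: size $\epsilon\nu^{1/3}$ $\longrightarrow$ uniform Landau damping for Fokker–Planck collisions (see [BZZ24] for Gevrey data);
- [CLN23]: size $\epsilon\nu^{1/3}$ $\longrightarrow$ uniform Landau damping for Landau collisions;
- [ZZ26]: size exceeding $\nu^{1/3}$ by a logarithmic factor $\longrightarrow$ Sobolev norm inflation for Landau collisions.

Much less is known for $B\ne0$. Modes orthogonal to $B$ carry the undamped waves of Bernstein [Be58]. The closest earlier work is that of Bedrossian and Wang [BW20], who treat the linearized equation with Fokker–Planck collisions and $B$ along an axis. They prove uniform damping for the modes that are not orthogonal to $B$. We know of no nonlinear result with $B\neq0$ that is uniform in $\nu$.

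A field in an irrational direction has no orthogonal modes, but it has nearly orthogonal ones. Write $\Omega=|B|$, $\mathbf n=B/\Omega$, $k_\parallel=k\cdot\mathbf n$ and $k_\perp=k-k_\parallel\mathbf n$.

**Assumption 1.1.** The direction $\mathbf n$ is badly approximable: $\inf_{k\in\mathbb Z^3\setminus\{0\}}|k|^2|k_\parallel|>0$.

**Remark 1.1.** An example is $B$ parallel to $(1,2^{1/3},2^{2/3})$. These directions form a null set of full Hausdorff dimension [S69]. By Dirichlet's theorem the exponent $2$ cannot be lowered.

Let $P_0$ be the $x$-average, $P_{\ne}=1-P_0$, and let $f^\sharp$ denote $f$ composed with the free gyrating flow, see (2.2).

**Theorem 1.1.** *Let $B$ satisfy Assumption 1.1, let $N\ge17$ be an integer, and put $m=2N+8$. There are $\epsilon_0,\nu_0>0$, depending only on $B$ and $N$, such that the following holds for $0<\nu<\nu_0$. Suppose that $M+f_{\rm in}\ge0$, that $f_{\rm in}$ satisfies (1.3), and that*
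$$
\delta:=\|\langle v\rangle^mf_{\rm in}\|_{H^{N+1}_{x,v}}\le\epsilon_0\nu^{1/3}.
$$
*Then (1.2) has a unique global solution in the class of Section 3, $M+f\ge0$, and $f(t)\to0$ in $L^2$. For all $t\ge0$, with constants independent of $\nu$, we have:*

1. *Stability:* $\ \|\langle v\rangle^8f^\sharp(t)\|_{H^N}\lesssim\delta$.
2. *Enhanced Dissipation: for integers $0\le p\le N/4$,*
$$\|\langle v\rangle^8P_{\ne}f^\sharp(t)\|_{H^{N-4p}}\lesssim\delta\,\langle\nu^{1/3}t\rangle^{-p}.$$
3. *Landau Damping:*
$$|\rho_k(t)|\lesssim\delta\,(|k|+|k_\parallel|t)^{-N},\qquad \|E(t)\|_{L^\infty}\lesssim\delta\,\langle t\rangle^{-(N-1)/3}.$$

The second theorem shows that Assumption 1.1 is close to necessary.

**Theorem 1.2.** *Suppose that*
$$
\liminf_{|k|\to\infty}|k|^2(\log|k|)^{1/2}\,|k_\parallel|=0.\tag{1.4}
$$
*Let $\rho^\nu_k(t)e^{ik\cdot x}$ be the density of the solution of $\mathcal Lf+E\cdot\nabla_vM=0$ with data $e^{ik\cdot x}M$. Then for all $s,p,\nu_0>0$,*
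$$
\sup_{0<\nu<\nu_0}\ \sup_{k\ne0}\ \sup_{t\ge0}\ |k|^{-s}\langle t\rangle^p|\rho_k^\nu(t)|=\infty .
$$

**Remark 1.2.** By the Khintchine–Groshev theorem [Sp79], for almost every $B$ the inequality $|k_\parallel|<|k|^{-2}(\log|k|)^{-1}$ has infinitely many solutions. So (1.4) holds almost everywhere. In contrast, if $f_{\rm in}$ is independent of $x_3$, the proof of Theorem 1.1 uses Assumption 1.1 only for $k_3=0$, and that condition holds for almost every $B$.

**Remark 1.3.** The exponent $1/3$ equals the sharp one for $B=0$, but we do not prove that it is sharp for $B\ne0$. We also do not treat directions satisfying neither Assumption 1.1 nor (1.4). Theorem 1.2 excludes uniform damping, but not stability without a decay rate.

### 1.2. Outline and Main Challenges

The mechanism is visible in the free equation $\mathcal Tf=0$, for which
$$
\rho_k(t)=\int e^{-i\xi_k(t)\cdot v}f_{{\rm in},k}(v)\,dv .
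$$
Here $\xi_k(t)$ is a helix of radius $|k_\perp|/\Omega$, traversed at speed $|k|$ and advancing at speed $k_\parallel$. It stays near a given frequency for a time $|k|^{-1}$ on each turn, and it returns about $1+|k_\parallel|^{-1}$ times. Both the response of $f$ to $E$ and that of $\rho$ to $f$ are enlarged by these returns, while the Poisson equation gains one derivative. The total amplification is $|k|^{-2}(1+|k_\parallel|^{-1})$. It is bounded exactly under Assumption 1.1.

The main difficulties are the following.

- The nonlocal term $E\cdot\nabla_vM$ is not small. Unlike for $B=0$, it does not become small at high frequency.
- Echoes produced by $E\cdot\nabla_vf$ recur on every turn of the helix, and no derivative is left to spare.
- For nearly orthogonal modes with $|k|\gtrsim\nu^{-1/4}$, collisions are not a perturbation of the collisionless dispersion relation.

We address them as follows.

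- We adopt the scheme of Beekie and He [BH24] for monotone shear flows, which builds on [IJ23]. The solution is split into an auxiliary profile, whose equation has no nonlocal linear term, and a linear profile with zero data. Linear theory bounds the second by the Cauchy–Kovalevskaya ($CK$) term of the first.
- We adapt the damping and echo multipliers of [BVW18, WZ23, BH24] to helices. They are applied separately from the energy estimate, with collisions as a forcing, so they are never commuted with $Q$.
- For $|k|\gtrsim\nu^{-1/4}$ we bound the dielectric function from below by the entropy dissipation, using a commutator estimate in the spirit of [JLT22].

The vector field $Y$ and the growing top-order energy follow [CLN23]. Weights that decrease with the number of derivatives are from [G12], polynomial weights for $Q$ from [CM17], and the splitting of the zero mode from [C80]. A Diophantine field direction was used for magnetohydrodynamics in [L20].

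## 2. Notation and Coordinate System

### 2.1. Coordinate System

Let $Jv=v\times B$, $R(t)=e^{tJ}$, $\Lambda(t)=\int_0^tR(\tau)d\tau$ and $\xi_k(t)=\Lambda(t)^Tk$. Then $\Lambda(t)-t\,\mathbf n\otimes\mathbf n$ is bounded, and
$$
|\xi_k(t)|^2=k_\parallel^2t^2+2\Omega^{-2}|k_\perp|^2(1-\cos\Omega t).\tag{2.1}
$$
Define
$$
g^\sharp(t,x,v)=g(t,x+\Lambda(t)v,R(t)v),\qquad\text{so that}\quad\partial_tg^\sharp=(\mathcal Tg)^\sharp,\quad \widehat{g^\sharp}(k,\eta)=\hat g\big(k,R(\eta-\xi_k)\big).\tag{2.2}
$$
We use the commuting vector fields $\nabla_x$ and
$$
Y=\Lambda(t)^T\nabla_x+R(t)^T\nabla_v,\qquad \Gamma=\nu^{1/3}t\,\partial_\parallel,\qquad \partial_\parallel=\mathbf n\cdot\nabla_x .
$$
They satisfy $(Yg)^\sharp=\nabla_vg^\sharp$, $[\mathcal T,Y]=0$ and $[\mathcal T,\Gamma]=\nu^{1/3}\partial_\parallel$. Each obeys the Leibniz rule on $Q$, by translation invariance. Moreover,
$$
\nabla_v=R\,(Y-\Lambda^T\nabla_x)=RY-\nu^{-1/3}\mathbf n\,\Gamma+O(1)\nabla_x,\qquad t\partial_\parallel=\mathbf n\cdot(Y-\nabla_v),\tag{2.3}
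$$
where $O(1)$ is a bounded matrix depending only on $t$. We write
$$
Z^\alpha=\partial_x^{\alpha_1}Y^{\alpha_2}\Gamma^{\alpha_3},\qquad|\alpha|=|\alpha_1|+|\alpha_2|+2\alpha_3 .
$$
Note that $\Gamma$ has degree two.

We decompose $f=f^{\rm lin}+f^*$. The linear profile and the auxiliary profile solve
$$
\mathcal Lf^{\rm lin}=-E\cdot\nabla_vM,\qquad f^{\rm lin}(0)=0,\tag{2.4}
$$
$$
\mathcal Lf^*=-E\cdot\nabla_vf+\nu Q(f,f),\qquad f^*(0)=f_{\rm in}.\tag{2.5}
$$
Since $P_0E=0$, we have $P_0f^*=P_0f$. We put $\rho^*=\int f^*dv$.

### 2.2. Notations

1. The $k$-th Fourier coefficient in $x$ is $g_k$, and $\hat g(k,\eta)$ is its unitary Fourier transform in $v$. The $L^2$ norm is $\|\cdot\|$. Norms in time are taken on $[0,T]$.
2. Implicit constants may depend on $B$, $N$ and the exponents of the weights, but not on $\nu$, $T$ or $k$.
3. We set $\Theta_k(t)=|k|+|k_\parallel|t\approx|k|+|\xi_k(t)|$. Under Assumption 1.1,
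$$
\langle t\rangle^{1/3}\lesssim\Theta_k(t)\le|k|(1+t),\qquad k\ne0.\tag{2.6}
$$
4. For $\zeta\in\mathbb R^3$ let $|\zeta|_\sigma^2=\langle v\rangle^{-3}(|\zeta|^2+|v\times\zeta|^2)$, and let
$$\|h\|_\sigma^2=\int|\nabla_vh|_\sigma^2+\langle v\rangle^{-3}|h|^2\,dv .$$
The dual norm is $\|\cdot\|_{\sigma'}$. We have $\|\langle v\rangle^{-3/2}h\|_{H^1}\lesssim\|h\|_\sigma\le\|h\|_{H^1}$. Multiplication by a radial function in $W^{1,\infty}$ is bounded in both norms.
5. We write $\mathcal H=L^2(M^{-1}dv)$ and $\Pi u=\int(1,v,|v|^2)u\,dv$.

## 3. Bootstrap and Key Linear Estimates

Assumption 1.1 is in force until Section 6.4. Define
$$
\mathfrak c(t,k,\eta)=\frac{\nu|k|}{\langle\eta-\xi_k(t)\rangle^{4}}+\sum_{\ell\ne0}\frac1{|\ell|\,\langle k-\ell\rangle^4\,\langle\eta-\xi_\ell(t)\rangle^4},\qquad \mathcal W=\int_t^\infty e^{-\nu(\tau-t)}\mathfrak c(\tau,k,\eta)\,d\tau .
$$
The term $\ell=k$ captures Landau damping and the terms $\ell\ne k$ capture echoes. The first term takes over at very high frequency. Put
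$$
CK[h]=\int_0^T\sum_k\int\mathfrak c\,|\widehat{h^\sharp}|^2\,d\eta\,dt .
$$
By (2.2),
$$
CK[h]\ge\sum_{k\ne0}\big(|k|^{-1}+\nu|k|\big)\|h_k\|^2_{L^2_tH^{-2}_v}\ge\nu^{1/2}\|P_{\ne}h\|^2_{L^2_{t,x}H^{-2}_v}.\tag{3.1}
$$
Solutions are measured by
$$
\|h\|_{\mathbf E}=\|h\|_{L^\infty_tL^2}+\nu^{1/2}\|h\|_{L^2_{t,x}\sigma},\qquad \|h\|_{\mathbf X}=\|h\|_{\mathbf E}+CK[\langle v\rangle^{-2}h]^{1/2}.
$$
For forcing terms, let $[g]=\sup_t\|g^\sharp\|_{H^2_xH^2_v}$. We define $\|S\|_{\mathbf S}$ as the infimum of
$$
\|S_1\|_{L^1_tL^2}+\nu^{-1/2}\|S_2\|_{L^2_{t,x}\sigma'}+\sum_i\big\||\nabla_x|^{1/2}\Phi^i\big\|_{L^2_{t,x}}\,[\langle v\rangle^2g^i]
$$
over finite decompositions $S=S_1+S_2+\sum_i\Phi^i(t,x)g^i$ with $P_0\Phi^i=0$. The norm $\|S\|_{\mathbf S_0}$ is defined in the same way without the terms $\Phi^ig^i$.

Let $w_{q,\alpha}=\langle v\rangle^{q-2|\alpha|}$ and $w_\alpha=w_{m,\alpha}$. Set
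$$
\mathcal E_n(T)=\sum_{|\alpha|\le n}\|w_\alpha Z^\alpha f\|_{\mathbf E},\qquad \mathcal R[\rho]^2=\sum_{k\ne0}\frac1{|k|}\int_0^T\Theta_k^{2N}|\rho_k|^2dt .
$$
We work with solutions for which $\mathcal E_{N+1}(T)$ is finite for each $T$. The local theory is in Appendix A. The bootstrap hypothesis is
$$
\mathcal E_N(T)+\mathcal R[\rho]\le2C_0\delta.\tag{3.2}
$$

**Proposition 3.1.** *There are $C_0,\epsilon_0,\nu_0$ such that, in the setting of Theorem 1.1, (3.2) implies*
$$
\mathcal E_N(T)+\mathcal R[\rho]\le C_0\delta,\qquad \mathcal E_{N+1}(T)\lesssim\langle T\rangle^3\delta .
$$

The proof rests on two linear estimates. For the first, put $\mathfrak z[u]=\nu^{1/2}\|\langle v\rangle^2P_0u\|_{L^2_tL^2}$.

**Proposition 3.2.** *Let $q\ge2n+6$ and let $U(t,x)$ be Lipschitz in $x$. Assume that*
$$c_U:=\nu^{1/2}+\|U\|_{L^1_tL^\infty}+\|U\|_{L^2_tL^\infty}$$
*is small in terms of $n,q,B$. Put $S_\alpha=Z^\alpha\mathcal Lu+U\cdot\nabla_vZ^\alpha u$. Then, summing over $|\alpha|\le n$,*
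$$
\sum\|w_{q,\alpha}Z^\alpha u\|_{\mathbf E}\lesssim\mathfrak z[u]+\sum\Big(\|w_{q,\alpha}Z^\alpha u(0)\|+\|w_{q,\alpha}S_\alpha\|_{\mathbf S_0}\Big),\tag{3.3}
$$
$$
\sum\|w_{q,\alpha}Z^\alpha u\|_{\mathbf X}\lesssim\mathfrak z[u]+\sum\Big(\|w_{q,\alpha}Z^\alpha u(0)\|+\|w_{q,\alpha}S_\alpha\|_{\mathbf S}+\|w_{q-2,\alpha}U\cdot\nabla_vZ^\alpha u\|_{L^1_tL^2}\Big).\tag{3.4}
$$
*The same holds with the sums restricted to $Z^\alpha=Y^{\alpha_2}$, and on any interval $[t_0,T]$ with data at $t_0$.*

**Proposition 3.3.** *If $\nu$ is small, then $\mathcal R[\rho]\lesssim\mathcal R[\rho^*]$.*

Proposition 3.2 is proved in Section 5.1 and Proposition 3.3 in Section 6.

## 4. Preliminaries

### 4.1. Basic Properties of $Q$

Since $\nabla\cdot b[g]=-8\pi g$, we can write $Q=Q_1+Q_2$ with
$$Q_1(g,u)=\nabla\cdot(A[g]\nabla u),\qquad Q_2(g,u)=-b[g]\cdot\nabla u+8\pi gu .$$

**Lemma 4.1.** *Let $w=\langle v\rangle^q$ with $q\ge4$. For functions of $v$,*
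$$
\|wQ_1(g,u)\|_{\sigma'}\lesssim\|\langle v\rangle^4g\|\,\|wu\|_\sigma,\qquad\|wQ_2(g,u)\|\lesssim\|\langle v\rangle^6g\|_\sigma\|wu\|_\sigma,\tag{4.1}
$$
$$
\|wQ(\partial^\beta M,u)\|_{\sigma'}\lesssim\|wu\|_\sigma\ \ (\beta\ne0),\qquad\|M^{-1/2}Q(u,\partial^\beta M)\|_{\sigma'}\lesssim\|\langle v\rangle^2u\|\ \ (\text{all }\beta).\tag{4.2}
$$
*In particular $\|wLu\|_{H^{-1}}\lesssim\|wu\|_\sigma$. Moreover, there are $c,C_*>0$ such that, with $\chi_*=C_*\mathbf 1_{|v|\le C_*}$,*
$$
\langle wQ(M,u)-\chi_*wu,\,wu\rangle\le-c\|wu\|_\sigma^2.\tag{4.3}
$$

*Proof.* With $z=v-v_*$ we have
$$A[g]\zeta\cdot\zeta'=\int|z|^{-3}(z\times\zeta)\cdot(z\times\zeta')\,g(v_*)\,dv_* .$$
Where $|z|\ge\langle v\rangle/4$, use $|z\times\zeta|\lesssim\langle v_*\rangle\langle v\rangle^{3/2}|\zeta|_\sigma$. Elsewhere $\langle v_*\rangle\approx\langle v\rangle$, and Cauchy–Schwarz bounds the integral by $C\langle v\rangle^{-7/2}|\zeta||\zeta'|\,\|\langle v\rangle^4g\|$. The same splitting applies to $b[g]$, with $H^1\subset L^6$ in the second region. Hence
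$$
|A[g]\zeta\cdot\zeta'|\lesssim\|\langle v\rangle^4g\|\,|\zeta|_\sigma|\zeta'|_\sigma,\qquad|b[g]|\lesssim\langle v\rangle^{-2}\|\langle v\rangle^4g\|_{H^1}.\tag{4.4}
$$
Let $\varpi=\nabla\log w$, so that $|\varpi|_\sigma\lesssim\langle v\rangle^{-5/2}$. Integration by parts gives the first bound in (4.1). The second follows from (4.4) and
$$\|wgu\|\le\|\langle v\rangle^{3/2}g\|_{L^3}\|\langle v\rangle^{-3/2}wu\|_{L^6}.$$

Newton's theorem gives $b[M]=-2v|v|^{-3}\int_{|v_*|\le|v|}M\,dv_*$. Thus $|b[\partial^\beta M]|\lesssim\langle v\rangle^{-3}$ for $\beta\ne0$, which yields the first bound in (4.2). For the second, use $Q(u,g)=A[u]:\nabla^2g+8\pi ug$ and $\|A[u]\|_{L^\infty}\lesssim\|\langle v\rangle^2u\|$.

Finally, with $h=wu$,
$$
\langle wQ(M,u),h\rangle=-\int A[M]\nabla h\cdot\nabla h+\int\big(A[M]\varpi\cdot\varpi+4\pi M+b[M]\cdot\varpi\big)h^2 .
$$
The bracket is bounded and equals $-2q|v|^{-3}(1+o(1))$ at infinity. Also
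$$
A[M]\zeta\cdot\zeta\gtrsim\langle v\rangle^{-3}\int_{|v_*|\le1}|(v-v_*)\times\zeta|^2dv_*\gtrsim|\zeta|_\sigma^2.\tag{4.5}
$$
This proves (4.3). ∎

We use one result from [G02]. The operator $-L$ is symmetric and nonnegative on $\mathcal H$, with kernel spanned by $M$, $v_iM$ and $|v|^2M$. On the orthogonal complement of the kernel its quadratic form dominates $\|M^{-1/2}u\|_\sigma^2$. Consequently
$$
\|M^{-1/2}u\|_\sigma^2\lesssim\langle-Lu,u\rangle_{\mathcal H}+|\Pi u|^2.\tag{4.6}
$$

### 4.2. The Multiplier

**Lemma 4.2.** *For $\ell\ne0$ and $\eta\in\mathbb R^3$,*
$$
\int_0^\infty\langle\eta-\xi_\ell(t)\rangle^{-4}dt\lesssim\frac1{|\ell|}\Big(1+\frac1{|\ell_\parallel|}\Big)\lesssim|\ell| .\tag{4.7}
$$
*Furthermore, $0\le\mathcal W\lesssim1$.*

*Proof.* The integrand is at most $\langle\eta_\parallel-\ell_\parallel t\rangle^{-2}\langle\eta_\perp-(\xi_\ell)_\perp\rangle^{-2}$. If $|\ell_\parallel|\ge|\ell|/2$, the first factor has integral $O(|\ell|^{-1})$.

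Otherwise $(\xi_\ell)_\perp$ runs along a circle at speed $|\ell_\perp|\approx|\ell|$. A circle meets a disc of radius $r$ in length at most $2\pi r$. So the second factor has integral $O(|\ell|^{-1})$ over each period $2\pi/\Omega$. The suprema of the first factor over successive periods sum to $O(1+|\ell_\parallel|^{-1})$. This gives (4.7).

By (4.7), the sum in $\mathfrak c$ contributes at most $C\sum_j\langle j\rangle^{-4}$ to $\mathcal W$. In both cases above, the integral over one period is $O(|\ell|^{-1})$. Hence the first term of $\mathfrak c$ contributes at most $C\nu\sum_{j\ge0}e^{-2\pi\nu j/\Omega}\lesssim1$. ∎

### 4.3. Trilinear Lemma

**Lemma 4.3.** *If $\Phi=\Phi(t,x)$ and $P_0\Phi=0$, then*
$$
\int_0^T|\langle\Phi g,\varphi\rangle|\,dt\lesssim\big\||\nabla_x|^{1/2}\Phi\big\|_{L^2_{t,x}}\,[g]\;CK[\varphi]^{1/2}.
$$

*Proof.* We have $(\Phi g)^\sharp_k=\sum_\ell\Phi_\ell\,e^{i\xi_\ell\cdot v}g^\sharp_{k-\ell}$. Therefore
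$$
|\langle\Phi g,\varphi\rangle|\le\sum_{k,\,\ell\ne0}\Big(|\ell|^{1/2}|\Phi_\ell|\,\langle k-\ell\rangle^2\|g^\sharp_{k-\ell}\|_{H^2}\Big)\,\frac{\|\langle\eta-\xi_\ell\rangle^{-2}\widehat{\varphi^\sharp}(k,\cdot)\|}{|\ell|^{1/2}\langle k-\ell\rangle^2}.
$$
Apply Cauchy–Schwarz in $(t,k,\ell)$. ∎

**Lemma 4.4.** *If $\mathcal Th=S_1+S_2+\sum_i\Phi^ig^i$ with $P_0\Phi^i=0$, then*
$$
\begin{aligned}CK[h]\lesssim{}&\|h\|^2_{L^\infty_tL^2}+\nu\|h\|^2_{L^2_{t,x}H^1_v}+\|h\|_{L^\infty_tL^2}\|S_1\|_{L^1_tL^2}\\&+\nu^{-1}\|S_2\|^2_{L^2_{t,x}H^{-1}_v}+\Big(\sum_i\big\||\nabla_x|^{1/2}\Phi^i\big\|_{L^2_{t,x}}[g^i]\Big)^2 .\end{aligned}
$$

*Proof.* Let $\mathcal W$ act on $h$ by multiplying $\widehat{h^\sharp}$. By (2.2) it is also a Fourier multiplier in the original variables. By Lemma 4.2 it is therefore bounded on $L^2$, on $L^2_xH^1_v$, and for $CK^{1/2}$. Since $\partial_t\mathcal W=\nu\mathcal W-\mathfrak c$,
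$$
CK[h]=-\langle\mathcal Wh,h\rangle\Big|_0^T+\int_0^T\nu\langle\mathcal Wh,h\rangle+2\operatorname{Re}\langle\mathcal Th,\mathcal Wh\rangle\,dt .
$$
Estimate $S_1$ and $S_2$ by duality and $\Phi^ig^i$ by Lemma 4.3, and then absorb $CK[h]^{1/2}$. To ensure finiteness, first cut $\mathcal W$ off to $|k|\le K$ and then let $K\to\infty$. ∎

## 5. Energy Structures of the Auxiliary Equation

### 5.1. The Estimate of $\mathcal L$

*Proof of Proposition 3.2.* **Step 1: $n=0$.** Put $w=\langle v\rangle^q$, $h=wu$, $\tilde h=\langle v\rangle^{-2}h$ and $S=\mathcal Lu+U\cdot\nabla_vu$. We abbreviate
$$
\mathsf e=\|h\|_{\mathbf E},\qquad\kappa^2=CK[\tilde h],\qquad\mathsf s=\|wS\|_{\mathbf S},\qquad\mathsf u=\|\langle v\rangle^{-2}wU\cdot\nabla_vu\|_{L^1_tL^2}.
$$
Radial weights commute with $\mathcal T$, so
$$\mathcal T\tilde h=\langle v\rangle^{-2}w(S+\nu Lu-U\cdot\nabla_vu).$$
Since $\|\tilde h\|_{H^1_v}\lesssim\|h\|_\sigma$, Lemmas 4.1 and 4.4 give
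$$
\kappa^2\lesssim\mathsf e^2+\mathsf s^2+\mathsf e\,\mathsf u.\tag{5.1}
$$
Cauchy–Schwarz in time gives $\mathsf u\lesssim c_U\nu^{-1/2}\mathsf e$. Thus $\nu^{1/2}\kappa^2\lesssim c_U(\mathsf e^2+\mathsf s^2)$. Interpolating $L^2$ between $H^{-2}_v$ and $H^1_v$ and using (3.1), we find
$$
\nu\|\langle v\rangle^2P_{\ne}u\|^2_{L^2_tL^2}\le\nu\|P_{\ne}\tilde h\|^2_{L^2_tL^2}\lesssim(\nu^{1/2}\kappa^2)^{1/3}\mathsf e^{4/3}\lesssim c_U^{1/3}(\mathsf e^2+\mathsf s^2).\tag{5.2}
$$

Now test the equation with $w^2u$. The transport term reduces to $\int U\cdot\varpi\,h^2$, whose time integral is $O(c_U\mathsf e^2)$. By (4.2), (4.3) and Young's inequality,
$$
\mathsf e^2\lesssim\|h(0)\|^2+c_U\mathsf e^2+\nu\|\langle v\rangle^2u\|^2_{L^2_tL^2}+\int_0^T|\langle wS,h\rangle|\,dt .
$$
For small $c_U$, (5.2) then yields
$$
\mathsf e^2\lesssim\|h(0)\|^2+\mathfrak z[u]^2+\mathsf s^2+\int_0^T|\langle wS,h\rangle|\,dt .
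$$
The last integral is at most $\|wS\|_{\mathbf S_0}\mathsf e$, and $\mathsf s\le\|wS\|_{\mathbf S_0}$. This gives (3.3). By Lemma 4.3 and the identity $\langle\Phi g,h\rangle=\langle\Phi\langle v\rangle^2g,\tilde h\rangle$, the integral is also $O(\mathsf s(\mathsf e+\kappa))$. Together with (5.1) this gives (3.4).

**Step 2: Induction on $|\alpha|$.** We apply Step 1 to
$$(\mathcal L+U\cdot\nabla_v)Z^\alpha u=S_\alpha+[\mathcal L,Z^\alpha]u .$$
It suffices to bound $\mathfrak z[Z^\alpha u]$ and $\|w_{q,\alpha}[\mathcal L,Z^\alpha]u\|_{\mathbf S_0}$ by the $\mathbf E$ norms of lower degree.

If $\alpha\ne0$, then $P_0Z^\alpha u$ either vanishes or is a $v$-derivative of some $P_0Y^\gamma u$ with $|\gamma|=|\alpha|-1$. This controls $\mathfrak z[Z^\alpha u]$.

The commutator with $\nu L$ consists of terms $\nu Q(Y^\beta M,Z^\gamma u)$ and $\nu Q(Z^\gamma u,Y^\beta M)$ with $\beta\ne0$ and $|\gamma|<|\alpha|$. These are controlled by (4.2).

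The commutator with $\mathcal T$ is $\alpha_3\nu^{1/3}\partial_\parallel Z^\gamma u$, where $|\gamma|=|\alpha|-2$. On $t\le\nu^{-1/3}$, its weighted $L^1_tL^2$ norm is bounded by $C\|w_{q,\alpha}\partial_\parallel Z^\gamma u\|_{L^\infty_tL^2}$. On $t\ge\nu^{-1/3}$, (2.3) bounds that norm by a constant times
$$
\nu^{1/3}\|t^{-1}\|_{L^2(\nu^{-1/3},\infty)}\|w_{q,\alpha}(Y-\nabla_v)Z^\gamma u\|_{L^2_tL^2}\lesssim\|\langle v\rangle^2w_{q,\alpha}YZ^\gamma u\|_{\mathbf E}+\|\langle v\rangle^2w_{q,\alpha}Z^\gamma u\|_{\mathbf E}.
$$
Here $\langle v\rangle^2w_{q,\alpha}$ is the weight of degree $|\alpha|-1$, so the induction closes. If $Z^\alpha$ contains only $Y$, then so do all the lower-degree terms. ∎

### 5.2. The Estimate of $E$

For the rest of Section 5 we assume (3.2), with $C_0\delta$ small, and write $\mathcal R=\mathcal R[\rho]$.

The Fourier coefficients of $\int\partial_x^{\alpha_1}Y^{\alpha_2}f\,dv$ are $(ik)^{\alpha_1}(i\xi_k)^{\alpha_2}\rho_k$. Hence
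$$
\sum_{k\ne0}\Theta_k^{2N}|\rho_k(t)|^2\lesssim\mathcal E_N^2.\tag{5.3}
$$
We also have $|(Z^\beta E)_k|\lesssim\Theta_k^{|\beta|}|k|^{-1}|\rho_k|$. Using (2.6) and $\sum_{k\neq0}|k|^{-4}<\infty$, we obtain
$$
\begin{aligned}
\|Z^\beta E\|_{L^\infty_x}&\lesssim\langle t\rangle^{-(N-1-|\beta|)/3}\mathcal E_N,&&|\beta|\le N-1,\\
\big\||\nabla_x|^{1/2}Z^\beta E\big\|_{L^2_{t,x}}&\lesssim\mathcal R,&&|\beta|\le N,\\
\|Z^\beta E\|_{L^2_x}&\lesssim\langle t\rangle\,\mathcal E_N,&&|\beta|\le N+1.
\end{aligned}\tag{5.4}
$$
In particular Proposition 3.2 applies with $U=E$. By (2.3),
$$
\|w_\alpha\nabla_vZ^\gamma f(t)\|\lesssim\langle t\rangle\,\mathcal E_{|\gamma|+1}(t)\qquad\text{if }|\gamma|<|\alpha|.\tag{5.5}
$$

### 5.3. The Estimate of $Q(f,f)$

**Lemma 5.1.** *For $n\in\{N,N+1\}$ and $|\alpha|\le n$, we have $\|\nu w_\alpha Z^\alpha Q(f,f)\|_{\mathbf S_0}\lesssim\mathcal E_N\mathcal E_n$.*

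*Proof.* Consider $Q(Z^\beta f,Z^\gamma f)$ with $\beta+\gamma=\alpha$. By (4.1), we place $\nu Q_1$ in $L^2_{t,x}\sigma'$ and $\nu Q_2$ in $L^1_tL^2$. Every weight of degree at most $N+1$ dominates $\langle v\rangle^6$.

If $|\beta|\le N-2$, apply $H^2_x\subset L^\infty_x$ to $Z^\beta f$. Otherwise $|\gamma|\le2$ and $|\gamma|+2\le|\alpha|$, and we apply the embedding to $w_\alpha Z^\gamma f$. ∎

### 5.4. The Estimate of $P_0f$

**Lemma 5.2.** *We have $\mathfrak z[f]=\mathfrak z[f^*]\lesssim\delta+\mathcal E_N^2$.*

*Proof.* Let $w=\langle v\rangle^6$. The function $u=P_0f$ solves
$$\mathcal Lu=S:=P_0\big(\nu Q(f,f)-E\cdot\nabla_vf\big).$$
Lemma 5.1, (5.4) and (5.5) give $\|wS\|_{\mathbf S_0}\lesssim\mathcal E_N^2$. Write $u=u_1+u_2$, where
$$
\begin{aligned}&\mathcal Tu_1-\nu Q(M,u_1)+\nu\chi_*u_1=S,&&u_1(0)=u(0),\\&\mathcal Lu_2=\nu\big(\chi_*u_1+Q(u_1,M)\big),&&u_2(0)=0 .\end{aligned}
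$$
By (4.3), $\|wu_1\|_{\mathbf E}\lesssim\delta+\mathcal E_N^2$.

By (1.3), $|\Pi u_2|\lesssim\|E\|^2+\|wu_1\|_\sigma$. The energy estimate for $u_2$ in $\mathcal H$, with (4.2) and (4.6), therefore gives
$$
\|M^{-1/2}u_2\|_{\mathbf E}\lesssim\|wu_1\|_{\mathbf E}+\nu^{1/2}\|E\|^2_{L^4_tL^2}\lesssim\delta+\mathcal E_N^2 .
$$
Adding the two bounds proves the lemma. ∎

### 5.5. The Estimate of $\mathcal E_{N+1}$

**Lemma 5.3.** *For $t\le T$, we have $\mathcal E_{N+1}(t)\lesssim\delta+\langle t\rangle^3\mathcal E_N(t)$.*

*Proof.* Apply (3.3) to $f$ on $[0,t]$, with $U=E$, $q=m$ and $n=N+1$. The forcing is
$$
S_\alpha=-Z^\alpha(E\cdot\nabla_vM)-[Z^\alpha,E\cdot\nabla_v]f+\nu Z^\alpha Q(f,f).\tag{5.6}
$$
By (5.4), the first term is $O(\langle t\rangle^2\mathcal E_N)$ in weighted $L^1_tL^2$.

The second is a sum of terms $Z^\beta E\cdot\nabla_vZ^\gamma f$ with $\beta+\gamma=\alpha$ and $\beta\ne0$. By (5.4) and (5.5), their weighted $L^1_tL^2$ norms are bounded by a constant times:

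- $\mathcal E_N\mathcal E_{N+1}$, if $|\beta|=1$;
- $\langle t\rangle^2\mathcal E_N^2$, if $2\le|\beta|\le N-1$;
- $\langle t\rangle^3\mathcal E_N^2$, if $|\beta|\ge N$. Here $|\gamma|\le1$, and we place $\nabla_vZ^\gamma f$ in $L^\infty_xL^2_v$.

Add Lemmas 5.1 and 5.2, and absorb $\mathcal E_N\mathcal E_{N+1}$. ∎

### 5.6. The Estimate of $E\cdot\nabla_vf$

**Lemma 5.4.** *For $|\alpha|\le N$,*
$$
\|w_\alpha[Z^\alpha,E\cdot\nabla_v]f\|_{\mathbf S}+\|\langle v\rangle^{-2}w_\alpha E\cdot\nabla_vZ^\alpha f\|_{L^1_tL^2}\lesssim\mathcal E_N\big(\delta+\mathcal E_N+\nu^{-1/3}\mathcal R\big).
$$

*Proof.* By (5.4), (5.5) and Lemma 5.3, the second term is bounded by a constant times
$$
\mathcal E_N(\delta+\mathcal E_N)\int_0^\infty\langle t\rangle^{4-(N-1)/3}dt .
$$
The integral converges because $N\ge17$.

Now consider $Z^\beta E\cdot\nabla_vZ^\gamma f$ with $\beta+\gamma=\alpha$ and $\beta\ne0$. If $|\beta|\le N-8$, then $\langle t\rangle\|Z^\beta E\|_{L^\infty}\lesssim\langle t\rangle^{-4/3}\mathcal E_N$. The term is then $O(\mathcal E_N^2)$ in weighted $L^1_tL^2$.

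If $|\beta|\ge N-7$, we treat it as an echo term $\Phi g$, with $\Phi=Z^\beta E$ and $g=w_\alpha\nabla_vZ^\gamma f$. By (2.3), the norm $[\langle v\rangle^2g]$ involves fields of degree at most $|\gamma|+6\le|\alpha|-1$, and one factor $\nu^{-1/3}$. Hence $[\langle v\rangle^2g]\lesssim\nu^{-1/3}\mathcal E_N$, and (5.4) completes the proof. ∎

This last step is the only one that requires $\delta\lesssim\nu^{1/3}$.

### 5.7. Proof of Proposition 3.1 and Theorem 1.1

Put
$$\mathcal N=\delta+\nu^{-1/3}(\delta+\mathcal E_N+\mathcal R)^2 .$$
Apply (3.4) to the auxiliary equation (2.5), with $U=0$, $q=m-2$ and $n=N$. Lemmas 5.1, 5.2 and 5.4 give
$$
\sum_{|\alpha|\le N}\|w_{m-2,\alpha}Z^\alpha f^*\|_{\mathbf X}\lesssim\mathcal N .
$$
For $q'\ge4$ we have $|\int g\,dv|\lesssim\|\langle v\rangle^{q'}g\|_{H^{-2}}$. Arguing as for (5.3) and using (3.1), we deduce $\mathcal R[\rho^*]\lesssim\mathcal N$. Proposition 3.3 then yields $\mathcal R\lesssim\mathcal N$.

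Next apply (3.4) to $f$, with $U=E$, $q=m$ and $n=N$. The first term of (5.6) is a sum of echo terms $Z^\beta E\cdot\nabla_vZ^\gamma M$. By (5.4) its weighted $\mathbf S$ norm is $O(\mathcal R)$. Hence $\mathcal E_N\lesssim\mathcal R+\mathcal N$.

Altogether, (3.2) implies
$$
\mathcal E_N+\mathcal R\le C\delta\,(1+C_0^2\epsilon_0),
$$
where $C$ is independent of $C_0$. Take $C_0\ge2C$ large enough that $\mathcal E_N(0)\le C_0\delta$, and then take $\epsilon_0$ small. With Lemma 5.3, this proves Proposition 3.1.

By Appendix A and continuity, the solution is global and $\mathcal E_N\le C_0\delta$ for all $T$. Since $w_\alpha\ge\langle v\rangle^8$ for $|\alpha|\le N$, statement (1) of Theorem 1.1 follows. Statement (3) is contained in (5.3) and (5.4).

For statement (2), note that $\nu^{1/3}t\lesssim|k|^2\cdot\nu^{1/3}t|k_\parallel|$ for $k\ne0$. Each power of $\nu^{1/3}t$ therefore costs the operator $\Delta_x\Gamma$, which has degree four.

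Finally, $\|f\|^2$ is integrable in time because $\mathcal E_0$ is bounded. So is its derivative, by the energy identity and the bounds above. Hence $\|f(t)\|\to0$. ∎

## 6. Analysis of the Linear Equation

### 6.1. The Volterra Kernel

The operator $\mathcal A_k=ik\cdot v+Jv\cdot\nabla_v-\nu L$ generates contractions $e^{-t\mathcal A_k}$ on $\mathcal H$, and $\mathcal A_kM=ik\cdot vM$. Define
$$
G_k(t)=\int e^{-t\mathcal A_k}M\,dv,\qquad K_k(t)=\frac1{|k|^2}\int e^{-t\mathcal A_k}(ik\cdot vM)\,dv=-\frac{G_k'(t)}{|k|^2}.
$$
Since $E_k=-ik|k|^{-2}\rho_k$, Duhamel's formula for (2.4) gives
$$
\rho_k(t)+\int_0^tK_k(t-\tau)\rho_k(\tau)\,d\tau=\rho_k^*(t).\tag{6.1}
$$
Let $\mathcal G_k(\lambda)=\int_0^\infty e^{-\lambda t}G_k\,dt$. The dielectric function is
$$
\mathcal D_k(\lambda)=1+\int_0^\infty e^{-\lambda t}K_k\,dt=1+\frac{1-\lambda\mathcal G_k(\lambda)}{|k|^2}.\tag{6.2}
$$
On the imaginary axis,
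$$
\mathcal D_k(i\omega)=1+|k|^{-2}-iX_k(\omega),\qquad X_k(\omega)=|k|^{-2}\omega\,\mathcal G_k(i\omega).\tag{6.3}
$$
A superscript $0$ will refer to $\nu=0$. Thus $G^0_k=e^{-|\xi_k|^2/2}$.

**Lemma 6.1.** *For small $\nu$ and all $k\ne0$,*
$$
|G_k|+|k||K_k|+|K_k'|\lesssim\langle\xi_k(t)\rangle^{-N-4},\qquad\|K_k-K_k^0\|_{L^1(0,\infty)}\lesssim\nu^{1/2}|k|^2 .
$$

*Proof.* Let $\varphi$ be $M$ or $v_jM$, and let $u=e^{ik\cdot x}e^{-t\mathcal A_k}\varphi$. Apply (3.3) with $U=0$ and only the fields $Y$. Since $P_0u=0$, we get $\|\langle v\rangle^6u_k^\sharp\|_{H^{N+4}_v}\lesssim1$. For a fixed polynomial $\psi$ of degree at most one, it follows that
$$
\Big|\int\psi u_k\,dv\Big|=\Big|\int\psi(Rv)e^{-i\xi_k\cdot v}u_k^\sharp\,dv\Big|\lesssim\langle\xi_k\rangle^{-N-4}.
$$
This bounds $G_k$ and $K_k$. It also bounds $K_k'$, because $\int\mathcal A_kg\,dv=\int ik\cdot v\,g\,dv$.

The collisionless solution is $u_k^0=e^{-i\xi_k\cdot R^Tv}\varphi(R^Tv)$, so $\|Lu_k^0\|_{\mathcal H}\lesssim\langle\xi_k\rangle^2$. Duhamel's formula and contractivity give
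$$
|G_k-G_k^0|+|k||K_k-K_k^0|\lesssim\nu\int_0^t\langle\xi_k(\tau)\rangle^2d\tau.\tag{6.4}
$$
By (2.1) and Assumption 1.1,
$$t\lesssim|k|^2\langle\xi_k(t)\rangle,\qquad \langle\xi_k(\tau)\rangle\lesssim|k|\langle\xi_k(t)\rangle\quad(\tau\le t).$$
Hence $|K_k-K_k^0|\lesssim\nu|k|^3\langle\xi_k\rangle^3$. We also know that $|K_k|+|K^0_k|\lesssim|k|^{-1}\langle\xi_k\rangle^{-11}$. The geometric mean of these two bounds is $\nu^{1/2}|k|\langle\xi_k\rangle^{-4}$, and we integrate it using (4.7). ∎

### 6.2. The Dielectric Function

We first recall Bernstein's expansion [Be58]. With $r=|k_\perp|/\Omega$,
$$
e^{-r^2(1-\cos\phi)}=\sum_{n\in\mathbb Z}\Upsilon_ne^{in\phi},\qquad\Upsilon_n=e^{-r^2}I_n(r^2)\ge0,\qquad\sum\Upsilon_n=1,\qquad\sum n^2\Upsilon_n=r^2,
$$
where $I_n$ is the modified Bessel function. The left side has total variation at most $2$ over a period, so $|n|\Upsilon_n\le1/\pi$.

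Let $\mathfrak h(y)=\int_0^\infty e^{-iyt-t^2/2}dt$. Then
$$
\operatorname{Re}\mathfrak h(y)=\sqrt{\pi/2}\,e^{-y^2/2},\qquad|\mathfrak h(y)|\lesssim\langle y\rangle^{-1},\qquad\lim_{y\to\infty}iy\,\mathfrak h(y)=1 .
$$
For $k_\parallel\ne0$, put
$$\theta_k=|k|^{-2}|k_\parallel|^{-1},\qquad y_n=\frac{\omega-n\Omega}{|k_\parallel|}.$$
If $n$ is an integer nearest to $\omega/\Omega$, then
$$
X_k^0(\omega)=\theta_k\,\omega\sum_j\Upsilon_j\mathfrak h(y_j)=\theta_k\,\omega\Upsilon_n\mathfrak h(y_n)+O(|k|^{-1}),\qquad|\omega|\Upsilon_n\lesssim1.\tag{6.5}
$$
Indeed, $|\omega|/|\omega-j\Omega|\le1+2|j|$ for $j\ne n$, and $\sum|j|\Upsilon_j\le r$. Neither (6.4) nor (6.5) uses Assumption 1.1.

The next lemma replaces (6.5) when collisions matter. On each turn, the helix spends most of its time at frequencies of size $|k|$, where the dissipation is strong.

**Lemma 6.2.** *For $\operatorname{Re}\lambda\ge0$ we have $\operatorname{Re}\mathcal G_k\ge\operatorname{Re}\lambda\,|\mathcal G_k|^2$. If $|k|$ is large in terms of $B$, then also*
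$$
|\mathcal G_k(\lambda)|^2\lesssim\big(1+\nu^{-1}|k|^{-3}\big)\operatorname{Re}\mathcal G_k(\lambda)+1 .
$$

*Proof.* Since $G_k\in L^1$, we may assume $\operatorname{Re}\lambda>0$. Let $u=(\lambda+\mathcal A_k)^{-1}M$. Then $\mathcal G_k=\langle u,M\rangle_{\mathcal H}$, and
$$
\operatorname{Re}\mathcal G_k=\operatorname{Re}\lambda\,\|u\|^2_{\mathcal H}+\nu\langle-Lu,u\rangle_{\mathcal H}.\tag{6.6}
$$
As $\|M\|_{\mathcal H}=1$, the first claim follows.

Let $h=\langle v\rangle^4u$. Then $|\mathcal G_k|+|\Pi u|\lesssim\|h\|_{H^{-1}}$. By (4.6) and (6.6),
$$
\|h\|_{H^1}^2\lesssim\nu^{-1}\operatorname{Re}\mathcal G_k+\|h\|^2_{H^{-1}},\qquad\operatorname{Re}\lambda\,\|h\|^2\lesssim\operatorname{Re}\mathcal G_k.\tag{6.7}
$$
On the Fourier side,
$$
\big(\lambda-(k-J\eta)\cdot\nabla_\eta\big)\hat h=\widehat{\langle v\rangle^4M}+\nu\,\widehat{\langle v\rangle^4Lu},
$$
and $\|\langle v\rangle^4Lu\|_{H^{-1}}\lesssim\|h\|_{H^1}$ by Lemma 4.1.

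Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ near $0$ and supported in the ball of radius $1/(2\Omega)$. Put
$$
W(\eta)=\chi(\eta/|k|)\arctan(k\cdot\eta/|k|).
$$
On the support of $W$ we have $|J\eta|\le|k|/2$. Where $\chi(\eta/|k|)\ne1$ we have $|\eta|\gtrsim|k|$. Therefore
$$
(k-J\eta)\cdot\nabla W\ge\tfrac12|k|\langle\eta\rangle^{-2}-C|k|^{-2}|\eta|^2 .
$$
Multiply the equation by $W\bar{\hat h}$, integrate, and take the real part. The field $k-J\eta$ is divergence free, so
$$
|k|\,\|h\|^2_{H^{-1}}\lesssim(|k|^{-2}+\nu)\|h\|_{H^1}^2+\operatorname{Re}\lambda\,\|h\|^2+\|h\|_{H^{-1}} .
$$
Insert (6.7) and absorb $\|h\|^2_{H^{-1}}$ for large $|k|$. ∎

**Proposition 6.3.** *For small $\nu$, we have $|\mathcal D_k(\lambda)|\gtrsim1$ for all $k\ne0$ and $\operatorname{Re}\lambda\ge0$.*

*Proof.* If $\mathcal D_k(\lambda)=0$ with $\operatorname{Re}\lambda>0$, then $\mathcal G_k=(1+|k|^2)/\lambda$. This contradicts the first claim of Lemma 6.2. Moreover $\mathcal D_k\to1$ at infinity, since $K_k\in L^1$. By the maximum principle for $1/\mathcal D_k$, it suffices to consider $\lambda=i\omega$. By (6.3),
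$$
|\mathcal D_k|\ge|\operatorname{Re}X_k|,\qquad\text{and}\qquad|\mathcal D_k|\le\tfrac12\ \Longrightarrow\ |X_k|\ge\tfrac12.\tag{6.8}
$$

**Step 1: $\nu=0$.** By (6.5), $\operatorname{Re}X_k^0\ne0$ for $\omega\ne0$, and $\mathcal D_k^0(0)=1+|k|^{-2}$. This gives a lower bound on any finite set of modes.

Let $|k|$ be large and suppose $|\mathcal D^0_k(i\omega)|\le1/2$. Put $a=\theta_k|\omega|\Upsilon_n$. Then (6.5) gives $a|\mathfrak h(y_n)|\ge1/4$, and Assumption 1.1 gives $a\lesssim1$. Hence $a\gtrsim1$ and $|y_n|\lesssim1$. All terms of $\operatorname{Re}X_k^0$ have the same sign, so
$$|\operatorname{Re}X_k^0|\ge a\operatorname{Re}\mathfrak h(y_n)\gtrsim1 .$$
Thus $|\mathcal D_k^0(i\omega)|\gtrsim1$ uniformly in $k$ and $\omega$.

**Step 2: $\nu|k|^4\le c_1$.** For a small constant $c_1$, the bound follows from Step 1 and Lemma 6.1.

**Step 3: $\nu|k|^4>c_1$.** Here $|k|$ is large if $\nu$ is small. Suppose $|\mathcal D_k(i\omega)|\le1/2$. We have $K_k(0)=0$, and $\|K_k'\|_{L^1}\lesssim|k|$ by Lemma 6.1 and (4.7). Integration by parts in (6.2) therefore shows that $|\omega|\lesssim|k|$. By (6.8),
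$$|\mathcal G_k|\ge\frac{|k|^2}{2|\omega|}\gtrsim|k| .$$
Since $\nu^{-1}|k|^{-3}\le|k|/c_1$, Lemma 6.2 gives $\operatorname{Re}\mathcal G_k\gtrsim|\mathcal G_k|^2/|k|$. Consequently
$$
|\mathcal D_k|\ge|k|^{-2}|\omega|\operatorname{Re}\mathcal G_k\gtrsim|X_k|\,\frac{|\mathcal G_k|}{|k|}\gtrsim1 .\qquad∎
$$

### 6.3. Proof of Proposition 3.3

Let $\mathbf K$ be the convolution operator in (6.1). By Proposition 6.3, the Paley–Wiener theorem and causality, $(1+\mathbf K)^{-1}$ is bounded on $L^2(0,T)$, uniformly in $k$, $\nu$ and $T$. For $1\le j\le N$ and $\tau\le t$,
$$
|\Theta_k(t)^j-\Theta_k(\tau)^j|\lesssim\langle k_\parallel(t-\tau)\rangle^j\,\Theta_k(\tau)^{j-1}.
$$
Lemma 6.1 and (4.7) give $\int_0^\infty\langle k_\parallel t\rangle^N|K_k|\,dt\lesssim1$. Commuting $\Theta_k^j$ with $\mathbf K$ and using Young's inequality, we obtain
$$
\|\Theta_k^j\rho_k\|_{L^2_t}\lesssim\|\Theta_k^j\rho_k^*\|_{L^2_t}+\|\Theta_k^{j-1}\rho_k\|_{L^2_t}.
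$$
Induction on $j$ and summation in $k$ finish the proof. ∎

### 6.4. Proof of Theorem 1.2

We now drop Assumption 1.1. Suppose the supremum in Theorem 1.2 is finite. We may take $p<1$.

The density $\rho_k^\nu$ solves (6.1) with right side $G_k$. By (6.4), it converges locally uniformly to $\rho_k^0$ as $\nu\to0$. Hence $|\rho_k^0|\le C|k|^s\langle t\rangle^{-p}$. Taking Laplace transforms, we get
$$
|\mathcal G_k^0(\lambda)|\le C|k|^s(\operatorname{Re}\lambda)^{p-1}|\mathcal D_k^0(\lambda)|,\qquad\operatorname{Re}\lambda>0.\tag{6.9}
$$
If $k_\parallel=0$ for some $k\ne0$, then $\lambda\mathcal G_k^0(\lambda)\to\Upsilon_0>0$ as $\lambda\downarrow0$, while $\mathcal D^0_k$ stays bounded. This contradicts (6.9).

Otherwise, (1.4) provides a sequence of modes with $|k|\to\infty$ and $\theta_k^2/\log|k|\to\infty$. Along it $r\approx|k|$. The distribution $(\Upsilon_n)$, rescaled by $r$, converges to a standard Gaussian, as its characteristic function shows. So there is an integer $n\in[r,2r]$ with $n\Upsilon_n\gtrsim1$.

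Take $\omega=n\Omega+|k_\parallel|y$ with $y\approx\theta_k$. Then $\omega-n\Omega\approx|k|^{-2}$, so (6.5) applies and $\omega\Upsilon_n\approx1$. Thus
$$
\operatorname{Re}\mathcal D_k^0(i\omega)=1-\frac{\theta_k\,\omega\Upsilon_n}{y}+o(1).
$$
For suitable constants $c,C>0$, this changes sign on $c\theta_k\le y\le C\theta_k$. Let $\omega_*$ be a zero. There all $|y_j|\ge c\theta_k$. With $\varepsilon=e^{-c^2\theta_k^2/2}$, (6.5) gives
$$
|\mathcal D_k^0(i\omega_*)|=|\operatorname{Re}X_k^0(\omega_*)|\lesssim|k|\,\theta_k\,\varepsilon .
$$
The explicit formula for $G_k^0$ gives $|K_k^0|\lesssim|k|^{-1}\langle k_\parallel t\rangle^{-4}$. Hence $|\partial_\lambda\mathcal D_k^0|\lesssim|k|^{-1}k_\parallel^{-2}=|k|^3\theta_k^2$ on $\operatorname{Re}\lambda\ge0$. At $\lambda=\varepsilon+i\omega_*$ we conclude that
$$|\mathcal D_k^0(\lambda)|\lesssim|k|^3\theta_k^2\,\varepsilon\to0 .$$
By (6.2), $|\mathcal G_k^0(\lambda)|\gtrsim|k|^2/|\lambda|\gtrsim1$. Now (6.9) yields
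$$
1\lesssim|k|^{s+3}\,\theta_k^2\,e^{-pc^2\theta_k^2/2}.
$$
The right side tends to zero because $\theta_k^2/\log|k|\to\infty$. This contradiction proves the theorem. ∎

## Appendix A. Local Theory

The linear problems above are solved by the standard variational method, using (4.3) or (4.6). The field $(v,Jv+U)$ is Lipschitz and divergence free, and $Jv$ is tangent to spheres. Radial truncation and Friedrichs mollification therefore justify the energy identities and give continuity in time.

Let $a_n=\sum_{|\alpha|\le n}\|w_\alpha Z^\alpha f(t_0)\|$. Suppose that $a_N$ is below a small constant independent of $\nu$ and $t_0$, and that $a_{N+1}<\infty$. On $[t_0,t_0+\tau]$ with $\tau\le1$, start from $f^{(0)}=0$ and iterate
$$
(\mathcal L+E^{(i)}\cdot\nabla_v)f^{(i+1)}=-E^{(i)}\cdot\nabla_vM+\nu Q(f^{(i)},f^{(i)}),\qquad f^{(i+1)}(t_0)=f(t_0).
$$
The estimates in Lemmas 5.1 and 5.3 are bilinear. On this interval $\mathfrak z$ and all field terms gain a factor $\tau^{1/2}$. So (3.3) gives, for $n=N,N+1$,
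$$
\mathcal E_n^{(i+1)}\le C\big(a_n+\mathcal E_N^{(i)}\mathcal E_n^{(i)}\big)+C(t_0)\,\tau^{1/2}\big(1+\mathcal E^{(i)}_{N+1}\big)\big(\mathcal E_n^{(i)}+\mathcal E_n^{(i+1)}\big).
$$
For $\tau$ small in terms of $t_0$ and $a_{N+1}$, the iterates satisfy $\mathcal E^{(i)}_n\le2Ca_n$.

Differences are estimated in the same way, at degree $N$ with the weights $w_{m-2,\alpha}$. The only new term is $(E^{(i)}-E^{(i-1)})\cdot\nabla_vf^{(i)}$, and its second factor is controlled by $\mathcal E_{N+1}^{(i)}$. The scheme contracts. This gives existence, uniqueness, and continuation as long as $\mathcal E_N$ stays small and $\mathcal E_{N+1}$ stays finite.

Finally, (4.4), (4.5) and the smallness of $f$ give $A[F]\ge0$. Testing (1.1) with the negative part $F_-$ yields
$$\tfrac d{dt}\|F_-\|^2\le8\pi\nu\|F\|_{L^\infty}\|F_-\|^2 .$$
Hence $F\ge0$.
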